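\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\X}{\mathbf X}
\newcommand{\XX}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Backward uniqueness for rough and stochastic\\ evolution equations}
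\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the parabolic equation $du+Au\,dt=N(u)dt+F(u)\cdot d\X$ is backward unique. Let $\X$ be a $\gamma$-H\"older rough path, $\gamma\in(1/3,1)$, and let $F$ lose $\sigma$ powers of $A$. Backward uniqueness holds for every such path if $\sigma<\min(\gamma/2,\gamma-1/4)$, and it can fail above this value. Brownian transport noise lies beyond the threshold. We show that the solution operators of linear second order equations on the torus with such noise are nevertheless almost surely injective, with dense range. The range is also dense for the Jacobians of quasilinear stochastic equations.
\end{abstract}

{\small\textit{Mathematics Subject Classification ---} 60L50, 60H15, 35A02, 35K90, 37H05}

\tableofcontents

\section{Introduction}
This article is about the injectivity of parabolic flows with irregular forcing. Given a non-negative self-adjoint operator $A$ on a Hilbert space, we look at
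\begin{equation}\label{problem}
du_t+Au_t\,dt=N(u_t)\,dt+\sum_{i=1}^dF^i(u_t)\,d\X^i_t ,
\end{equation}
where $\X$ is a $\gamma$-H\"older rough path. We ask whether two solutions that agree at time $T$ agree at all earlier times. The dual question is whether the linearized flow has dense range. For $F=0$ both answers are positive when $N$ loses at most half a power of $A$, by the classical results of \cite{LM,AN,BT}. These properties are needed to treat a parabolic equation as a dynamical system. Injectivity is a standing hypothesis in the ergodic theory of \cite{LL,BY}, and density of the range of the Jacobian enters as a hypothesis in the H\"ormander theorem of Gerasimovi\v cs and Hairer \cite{GH}.

Forward in time, \eqref{problem} is well understood. Mild rough solutions were constructed in \cite{GT,GH,GHN} and, for quasilinear equations, by Hocquet and Neam\c tu \cite{HN}. The condition is that $F$ loses $\sigma<\gamma$ powers of $A$. Backward in time much less is known. For It\^o equations, Dirichlet quotients and Carleman estimates give uniqueness among \emph{adapted} solutions \cite{BN,Lu}. The exceptional set then depends on the initial datum. This does not make the flow injective, because a vector in the kernel of a random operator depends on the future of the noise. Pathwise statements have relied on a change of unknown that removes the noise, as Barbu and R\"ockner \cite{BR} do for linear multiplicative noise. No such change is available for a general non-local or unbounded $F$. For transport noise there is one, but it produces a principal part that is only H\"older continuous in time. Backward uniqueness is false in that class \cite{Mi,Ma}, and the optimal requirement on the modulus of continuity is Osgood's condition \cite{DP}. To our knowledge, injectivity has remained open in both situations.

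We settle the first situation by finding the critical loss,
\begin{equation}\label{threshold}
\sigma_*(\gamma)=\min\Big(\frac\gamma2,\ \gamma-\frac14\Big).
\end{equation}
Below it, backward uniqueness holds for every rough path (Theorem \ref{thm:main}). Above it, there are linear equations with a solution that vanishes in finite time (Theorem \ref{thm:sharp}). As $\gamma\to1$ we recover the classical exponent $1/2$. For Brownian regularity the threshold is $1/4$, and $\sigma=0$ is allowed for all $\gamma>1/3$.

The method comes from \cite{HN}. There a rough convolution is estimated through dyadic sums, and the smoothing of the propagator, recorded by a singular weight, pays for the spatial loss. We use this estimate for the shifted generator $A-\lambda$, where $\lambda\to\infty$ is the decay rate of a solution close to its extinction time. It controls time intervals of length $1/\lambda$. A convex weight in the spirit of \cite{LM} reduces the problem to a window of length $\lambda^{-1/2}$, which is much longer. To bridge the two scales we run the dyadic argument a second time, from the top down, and stop it at scale $1/\lambda$. The modes above $\lambda$ are propagated forward and those below $\lambda$ backward. Adaptedness plays no role, which is why the pathwise convolution is the right tool.

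Transport noise has $\sigma=1/2$, so Theorem \ref{thm:main} does not reach it. For Brownian drivers we settle this second situation by a probabilistic argument (Theorem \ref{thm:stoch}). As in \cite{HN}, we work with the evolution family $S_{t,s}$ generated path by path by a random operator $A_t$. Vectors orthogonal to the range of $S_{t,0}$ do not form adapted solutions, but the \emph{projection} onto all of them is adapted. We apply It\^o's formula to the trace of $A_t^{-p}$ against a regularization of this projection. The sign that makes this work is that of Brockett's double bracket flow \cite{Bro}.

Two cases are left open. The first is the endpoint $\sigma=\gamma-1/4$ for $\gamma\le1/2$. The second concerns nonlinear equations with transport noise or a quasilinear principal part, for which we prove that the Jacobian has dense range but not that the flow is injective.

\paragraph{Structure of the paper.}
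Section \ref{sec:prelim} fixes the setting and states the three theorems. Section \ref{sec:unit} estimates rough convolutions on short intervals. Section \ref{sec:bu} proves Theorem \ref{thm:main} and applies it to \eqref{problem}. The counterexample is built in Section \ref{sec:sharp}. Section \ref{sec:stoch} treats stochastic equations, using a trace inequality that is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $A\ge0$ be self-adjoint on a real separable Hilbert space $\cH$. We write $\cB_\beta$, $\beta\in\R$, for the scale with norms $|x|_\beta=|(1+A)^\beta x|_{\cH}$, and set
\[
\cL_\sigma=\cL(\cB_0,\cB_{-\sigma})\cap\cL(\cB_{-2},\cB_{-2-\sigma}),
\]
with norm $\|\cdot\|$. By interpolation, elements of $\cL_\sigma$ map $\cB_\beta$ to $\cB_{\beta-\sigma}$ for all $\beta\in[-2,0]$. Increments are denoted by $\delta y_{s,t}=y_t-y_s$ and $\delta\Xi_{s,m,t}=\Xi_{s,t}-\Xi_{s,m}-\Xi_{m,t}$. We put $[R]_{\mu,\beta}=\sup_{s<t}|R_{s,t}|_\beta/(t-s)^\mu$ and $\br\ell=\max(1,\ell)$.

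\subsection{Rough paths and controlled coefficients}
Throughout, $\gamma\in(\frac13,1)$, $\eta=\min(\gamma,\frac12)$ and $0\le\sigma<\eta$. A $\gamma$-H\"older rough path $\X=(X,\XX)$ in $\R^d$ satisfies
\[
|\delta X_{s,t}|\lesssim(t-s)^\gamma,\qquad|\XX_{s,t}|\lesssim(t-s)^{2\gamma},\qquad\delta\XX_{s,m,t}=\delta X_{s,m}\otimes\delta X_{m,t}.
\]
For $\gamma>\frac12$, $\XX$ is a Young integral. It need not be geometric otherwise. A pair $(y,y')$ with values in a Banach space is \emph{controlled} if $y$ is $\gamma$-H\"older, $y'$ is $\eta$-H\"older, and $R^y_{s,t}=\delta y_{s,t}-y'_s\cdot\delta X_{s,t}$ is $O((t-s)^{2\eta})$. We refer to \cite{FH} for the basic calculus and suppress the indices $1,\dots,d$.

\subsection{Notion of solution and main results}
Differences of solutions of \eqref{problem} satisfy linear equations of the form
\begin{equation}\label{linear}
du_t+Au_t\,dt=g_t\,dt+B_tu_t\cdot d\X_t .
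\end{equation}

\begin{definition}\label{def:sol}
Let $(B,B')$ be a controlled path in $\cL_\sigma^d$ and $g\in L^\infty(0,T;\cB_{-1/2})$. A path $u\in C([0,T];\cB_0)$ is a \emph{solution} of \eqref{linear} if
\[
[\delta u]_{\eta,-\eta}+[R^u]_{2\eta,-2\eta}<\infty,\qquad\text{where }R^u_{s,t}=\delta u_{s,t}-B_su_s\cdot\delta X_{s,t},
\]
and $\delta u_{s,t}=\int_s^t(g_r-Au_r)dr+\delta Z_{s,t}$ in $\cB_{-2}$. Here $Z=\int Bu\cdot d\X$ is the rough integral with local approximation
\begin{equation}\label{germ}
\Xi_{s,t}=Y_s\cdot\delta X_{s,t}+Y'_s:\XX_{s,t},\qquad Y=Bu,\quad Y'=(B'+BB)u .
\end{equation}
\end{definition}

These are the controlled paths of \cite{GHN}. The integral exists by \eqref{dXi} below. Multiplying a solution by a smooth scalar function of time gives a solution, with the drift prescribed by the product rule.

\begin{theorem}\label{thm:main}
Suppose that $\sigma<\gamma-\frac14$ if $\gamma\le\frac12$, and that $\sigma\le\frac\gamma2$ if $\gamma>\frac12$. Let $u$ solve \eqref{linear} with $|g_t|_{-1/2}\le C|u_t|_0$ for almost every $t$. If $u_T=0$, then $u\equiv0$.
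\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $\sigma_*(\gamma)<\sigma<\eta$. There exist an operator $A$ with compact resolvent, constant operators $B^1,\dots,B^4$ that map $\cB_\beta$ to $\cB_{\beta-\sigma}$ for all $\beta$, a time $T$ and a weakly geometric $\gamma$-H\"older rough path such that \eqref{linear} with $g=0$ has a solution with $u_0\neq0$ and $u_T=0$.
\end{theorem}

For the third result, let $W$ be a $d$-dimensional Brownian motion for a filtration that satisfies the usual conditions. A \emph{smooth field} is an adapted process with paths in $C([0,T];C^m(\T^n))$ for every $m$. It is a \emph{smooth It\^o field} if it has the form $q_0+\int q^0dt+\sum_k\int q^kdW^k$ with smooth fields $q^0,\dots,q^d$. Consider the scalar equation
\begin{equation}\label{spde}
dv=(a:\nabla^2v+D_tv)\,dt+\sum_{k=1}^d(\xi_k\cdot\nabla v+c_kv)\,dW^k\qquad\text{on }\T^n .
\end{equation}

\begin{assumption}\label{ass}
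The coefficients $a,\xi_k,c_k$ are smooth fields. The symmetric matrix $q=a-\frac12\sum_k\xi_k\otimes\xi_k$ is positive definite and is a smooth It\^o field. The process $D$ is adapted, with continuous paths in $\cL(H^{m+1},H^m)$ for every integer $m\ge0$.
\end{assumption}

Outside one null set, \eqref{spde} then has solution operators $U_{t,s}\in\cL(L^2)$ for all $0\le s\le t\le T$. Their construction is recalled in Section \ref{sec:stoch}.

\begin{theorem}\label{thm:stoch}
Let $p>1+\frac n2$ be an integer.
\begin{enumerate}[label=(\roman*)]
\item Under Assumption \ref{ass}, almost surely every $U_{t,s}$ has dense range.
\item Consider the Stratonovich equation
\begin{equation}\label{strat}
dv=\mathscr Lv\,dt+\sum_k(\xi_k\cdot\nabla v+c_kv)\circ dW^k,
\end{equation}
where $\mathscr L$ is a second order differential operator with positive definite principal coefficient, and all coefficients are smooth, deterministic and independent of time. Then almost surely every $U_{t,s}$ is injective and has dense range. Moreover there is an almost surely finite $K$ such that
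\begin{equation}\label{stab}
|U_{T,0}x|_{L^2}\ge|x|_{L^2}\exp\big(-K|x|_{H^p}^2/|x|_{L^2}^2\big)\qquad\text{for all }x\in H^p\setminus\{0\}.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{A lemma on dyadic sums}
The first part of the next lemma is a special case of the estimate in \cite[Sec.~2.5]{HN}. The second is the stopped version that we need on long intervals. All maps take values in a Banach space, and $m$ is the midpoint of the interval considered.

\begin{lemma}\label{lem:dyadic}
\begin{enumerate}[label=(\roman*)]
\item Let $\kappa\ge0$ and $\mu>\max(1,\kappa)$. If $|\delta J_{u,m,v}|\le c\,(v-u)^\mu(t-m)^{-\kappa}$ for all $[u,v]\subset[s,t]$, then the sums of $J$ over the dyadic partitions of $[s,t]$ converge to a limit $I$, and $|I-J_{s,t}|\lesssim c\,(t-s)^{\mu-\kappa}$.
\item Let $\mu>1$ and let $z$ be a path. Suppose that $|\delta z_{s,t}-J_{s,t}|\le c$ for $t-s\le1$, and that $|\delta J_{s,m,t}|\le c\,(t-s)^\mu$ for $t-s>1$. Then $|\delta z_{s,t}-J_{s,t}|\lesssim c\,\br{t-s}^\mu$ for all $s<t$.
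\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=t-s$. In (i), the sums of levels $k$ and $k+1$ differ by at most
\[
c\,(2^{-k}\ell)^{\mu-\kappa}\sum_{j=1}^{2^k}(j-\tfrac12)^{-\kappa}\lesssim c\,\ell^{\mu-\kappa}(k+1)2^{-k(\mu-\max(1,\kappa))},
\]
which is summable. In (ii), let $\ell>1$ and stop at the first level with mesh at most $1$. This level has at most $2\ell$ intervals, so its sum is within $2c\ell$ of $\delta z_{s,t}$. The earlier refinements cost at most $c\sum_k2^k(2^{-k}\ell)^\mu\lesssim c\,\ell^\mu$.
\end{proof}

\section{Rough convolutions at unit scale}\label{sec:unit}
We now study the equation obtained after rescaling and multiplying by an exponential. Put $L=A-1$ and $S_t=e^{-tL}$. For $t\in(0,1]$, with constants that do not depend on $A$,
\begin{equation}\label{smoothing}
|S_tx|_{\beta+\kappa}\lesssim t^{-\kappa}|x|_\beta\quad(\kappa\ge0),\qquad|(S_t-1)x|_{\beta-\kappa}\lesssim t^\kappa|x|_\beta\quad(0\le\kappa\le1).
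\end{equation}

\begin{assumption}\label{ass:norm}
There are constants $C_0,M\ge1$ and $\varrho\in(0,1]$ such that, for all real $s<t$,
\begin{gather*}
\|B_t\|+\|B'_t\|\le C_0,\qquad\|\delta B'_{s,t}\|\le C_0(t-s)^\eta,\qquad\|R^B_{s,t}\|\le\varrho(t-s)^{2\eta},\\
|\delta X_{s,t}|+\|\delta B_{s,t}\|\le\varrho(t-s)^\gamma,\qquad|\XX_{s,t}|\le\varrho^2(t-s)^{2\gamma}.
\end{gather*}
The path $w$ solves $dw+Lw\,dt=f\,dt+Bw\cdot d\X$ on $\R$. Both $w$ and $f$ vanish outside $[-2M,2M]$, and $|w_t|_0\le1$, $|f_t|_{-1/2}\le C_0/M$.
\end{assumption}

Under this assumption, implicit constants depend only on $C_0$, $d$ and the exponents. We define $Y,Y',\Xi,Z$ as in Definition \ref{def:sol}, with $w$ in place of $u$.

\begin{lemma}\label{lem:unit}
Let Assumption \ref{ass:norm} hold with $\varrho$ small enough. Then for $0\le t-s\le1$,
\begin{align}
|w_t-S_{t-s}w_s|_0&\lesssim\varrho+M^{-1},\label{unit1}\\
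|\delta Z_{s,t}-Y_s\cdot\delta X_{s,t}|_{-3}&\lesssim\varrho\,\nu_0,\qquad\text{where }\nu_0=\varrho+M^{-1}+\sup_r|Lw_r|_{-2}.\label{unit2}
\end{align}
\end{lemma}

\begin{proof}
Work on an interval of length one and put $\mathcal N=1+[\delta w]_{\eta,-\eta}+[R^w]_{2\eta,-2\eta}$, which is finite. Chen's relation gives
\begin{equation}\label{chen}
\delta\Xi_{u,m,v}=-R^Y_{u,m}\cdot\delta X_{m,v}-\delta Y'_{u,m}:\XX_{m,v},\qquad R^Y_{u,m}=B_uR^w_{u,m}+R^B_{u,m}w_u+\delta B_{u,m}\,\delta w_{u,m}.
\end{equation}
We have $[R^Y]_{2\eta,-2\eta-\sigma}+[\delta Y']_{\eta,-\eta-2\sigma}\lesssim\mathcal N$. Since $\sigma<\eta$, it follows that
\begin{equation}\label{dXi}
|\delta\Xi_{u,m,v}|_{-2\eta-\sigma}\lesssim\varrho\,\mathcal N(v-u)^{3\eta}.
\end{equation}

Fix $s<t$, put $h=t-s$, and let $J_{u,v}=S_{t-u}\Xi_{u,v}$. Then
\[
\delta J_{u,m,v}=S_{t-u}\,\delta\Xi_{u,m,v}+S_{t-m}(S_{m-u}-1)\Xi_{m,v}.
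\]
As $|Y|_{-\sigma}+|Y'|_{-2\sigma}\lesssim1$, \eqref{smoothing} shows that $(S_{m-u}-1)\Xi_{m,v}$ obeys the bound in \eqref{dXi} too. Hence $|\delta J_{u,m,v}|_{\kappa-2\eta-\sigma}\lesssim\varrho\mathcal N(v-u)^{3\eta}(t-m)^{-\kappa}$. Lemma \ref{lem:dyadic}(i) with $\kappa=\sigma+(2-j)\eta<3\eta$ shows that the dyadic sums converge to $S_h\Xi_{s,t}+\mathscr R_{s,t}$, where
\[
|\mathscr R_{s,t}|_{-j\eta}\lesssim\varrho\,\mathcal Nh^{j\eta},\qquad j=0,1,2.
\]
On each spectral subspace on which $A$ is bounded, this limit is the Stieltjes integral $\int_s^tS_{t-r}\,dZ_r$, and variation of constants applies. We obtain the mild formulation
\begin{equation}\label{mild}
w_t=S_hw_s+\int_s^tS_{t-r}f_r\,dr+S_h\Xi_{s,t}+\mathscr R_{s,t}.
\end{equation}
By \eqref{smoothing}, the remaining terms satisfy
\begin{gather*}
|(S_h-1)w_s|_{-j\eta}\lesssim h^{j\eta},\qquad\Big|\int_s^tS_{t-r}f_r\,dr\Big|_{-j\eta}\lesssim M^{-1}h^{j\eta}\qquad(j=0,1,2),\\
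|S_h\Xi_{s,t}|_{-j\eta}\lesssim\varrho h^{j\eta}\quad(j=0,1),\qquad|S_h\Xi_{s,t}-Y_s\cdot\delta X_{s,t}|_{-2\eta}\lesssim\varrho h^{2\eta}.
\end{gather*}
The cases $j=1,2$ give $\mathcal N\lesssim1+\varrho\mathcal N$, so $\mathcal N\lesssim1$ for small $\varrho$. The case $j=0$ then gives \eqref{unit1}.

For \eqref{unit2}, apply Lemma \ref{lem:dyadic}(i) with $\kappa=0$ to \eqref{dXi}. This yields $|\delta Z_{s,t}-Y_s\cdot\delta X_{s,t}|_{-2}\lesssim\varrho h^{2\eta}$. The equation reads
\[
R^w_{s,t}=\int_s^t(f_r-Lw_r)\,dr+\delta Z_{s,t}-Y_s\cdot\delta X_{s,t},
\]
so $[R^w]_{2\eta,-2}\lesssim\nu_0$. Going back to \eqref{chen} we find $[R^Y]_{2\eta,-3}\lesssim\nu_0$, and then $|\delta\Xi_{u,m,v}|_{-3}\lesssim(\varrho\nu_0+\varrho^2)(v-u)^{3\eta}$. One more use of Lemma \ref{lem:dyadic}(i), together with $|Y'_s:\XX_{s,t}|_{-3}\lesssim\varrho^2$, gives \eqref{unit2}.
\end{proof}

\section{Backward uniqueness below the threshold}\label{sec:bu}
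\subsection{An estimate on long intervals}
Let $\Pi_-$ and $\Pi_+$ be the spectral projections of $A$ for $[0,1)$ and $[1,2]$, and put $\Pi=\Pi_-+\Pi_+$. All the norms $|\cdot|_\beta$ are equivalent on the range of $\Pi$, with universal constants.

\begin{lemma}\label{lem:long}
Let $\theta\in(\frac12,1)$ and $\theta\ge\gamma$. There are $c,C>0$, depending only on $C_0$, $d$ and the exponents, such that Assumption \ref{ass:norm} and $\varrho M^\theta\le c$ imply
\[
|w_0|_0\le\int_\R|\Pi f_t|_0\,dt+C\big(\varrho M^\theta+M^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $z=\Pi Z$. This path is continuous, and constant on each side of $[-2M,2M]$. Therefore
\[
\zeta=\sup_{s<t}\frac{|\delta z_{s,t}|_0}{\br{t-s}^\theta}
\]
is finite, and the supremum can be restricted to that interval. Put $\nu=\zeta+M^{-\theta}$. We may take $c\le1$, so that $\varrho+M^{-1}\le2\nu$.

\emph{Step 1: high modes.} On the range of $1-\Pi$ we have $L\ge1$. By \eqref{unit1}, $|(1-\Pi)w_t|_0\le e^{-1}|(1-\Pi)w_{t-1}|_0+C(\varrho+M^{-1})$. Hence
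\begin{equation}\label{high}
\sup_t|(1-\Pi)w_t|_0\lesssim\varrho+M^{-1}.
\end{equation}

\emph{Step 2: $w$ varies slowly.} We claim that
\begin{equation}\label{slow}
|Lw_t|_{-2}\lesssim\nu,\qquad|\delta w_{s,t}|_0\lesssim\nu\br{t-s}^\theta .
\end{equation}
For $(1-\Pi)w$ this follows from \eqref{high}. Set $y=z+\int\Pi f\,dt$. Since $\min(t-s,4M)/M\lesssim((t-s)/M)^\theta$, we have $|\delta y_{s,t}|_0\lesssim\nu\br{t-s}^\theta$. As $w$ has compact support,
\begin{equation}\label{green}
\Pi_+w_s=\int_{-\infty}^se^{-(s-r)L}\Pi_+\,dy_r,\qquad\Pi_-w_s=-\int_s^\infty e^{(r-s)L}\Pi_-\,dy_r .
\end{equation}
Both kernels are contractions. We integrate by parts, as in the pathwise mild formula of \cite{PV}:
\[
\int_s^te^{-(t-r)L}\Pi_+\,dy_r=e^{-(t-s)L}\Pi_+\delta y_{s,t}+\int_s^tLe^{-(t-r)L}\Pi_+\delta y_{r,t}\,dr .
\]
The operator $Le^{-rL}\Pi_+$ has norm at most $1/\br r$, so
\begin{equation}\label{block}
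\Big|\int_s^te^{-(t-r)L}\Pi_+\,dy_r\Big|_0\lesssim\nu\br{t-s}^\theta .
\end{equation}
The same bound holds with $(z,\zeta)$ in place of $(y,\nu)$.

Let $\ell\ge1$ and let $\phi$ be a continuous function with $|\phi(\mu)|\le\min(1,\ell\mu)$ on $[0,1]$. Split the first integral in \eqref{green} into the blocks $[s-\ell,s]$ and $[s-2^{j+1}\ell,s-2^j\ell]$, $j\ge0$. The $j$-th block equals $e^{-2^j\ell L}$ applied to an integral of the form \eqref{block}, and $\phi(L)e^{-2^j\ell L}\Pi_+$ has norm at most $2^{-j}$. Since $\theta<1$,
\[
|\phi(L)\Pi_+w_s|_0\lesssim\nu\ell^\theta\sum_{j\ge0}2^{-j(1-\theta)}\lesssim\nu\ell^\theta .
\]
Take $\phi(\mu)=\mu$ and $\ell=1$ to get the first bound in \eqref{slow} for $\Pi_+w$. Take $\phi(\mu)=1-e^{-(t-s)\mu}$ and $\ell=\br{t-s}$, and add \eqref{block}, to get the second. The argument for $\Pi_-w$ is the same with time reversed and $-L$ in place of $L$.

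\emph{Step 3: sewing above unit scale.} Let $J_{s,t}=\Pi B_sw_s\cdot\delta X_{s,t}$. For $t-s\le1$, \eqref{unit2} and \eqref{slow} give $|\delta z_{s,t}-J_{s,t}|_0\lesssim\varrho\nu$. For $t-s>1$, \eqref{slow} and $\gamma\le\theta$ give
\[
|\delta J_{s,m,t}|_0=|\Pi\,\delta(Bw)_{s,m}\cdot\delta X_{m,t}|_0\lesssim\varrho\nu(t-s)^{2\theta}.
\]
Since $2\theta>1$, Lemma \ref{lem:dyadic}(ii) yields $|\delta z_{s,t}|_0\lesssim\varrho\br{t-s}^\theta+\varrho\nu\br{t-s}^{2\theta}$. Only $t-s\le4M$ matters, so
\[
\zeta\lesssim\varrho+\varrho M^\theta(\zeta+M^{-\theta}).
\]
For $c$ small we conclude that $\zeta\lesssim\varrho$.

\emph{Step 4: conclusion.} Use \eqref{green} at $s=0$. The contributions of $f$ add up to at most $\int|\Pi f_t|_0dt$. Those of $z$ are $O(\zeta M^\theta)=O(\varrho M^\theta)$ by \eqref{block} and its backward analogue. It remains to add \eqref{high}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
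The hypothesis on $\sigma$ allows us to fix $\theta\in(\frac12,1)$ with
\begin{equation}\label{theta}
\theta\ge\gamma,\qquad\sigma\le\gamma-\theta/2 .
\end{equation}
Freeze $\X$, $B$ and $B'$ outside $[0,T]$, and extend $u$ and $g$ by zero after $T$. Suppose that $u\not\equiv0$, and let $T^*=\sup\{t:u_t\ne0\}\in(0,T]$. Fix $0<\epsilon<\min(1,T^*)$ and put $t_0=T^*-\epsilon$. The constants below do not depend on $\epsilon$ or on the large parameter $k$.

\emph{Choice of a window.} Let $t_k$ maximize $e^{k(t-t_0)^2}|u_t|_0$ over $t\ge t_0$. There are times arbitrarily close to $T^*$ at which $u\ne0$, so $t_k\to T^*$ as $k\to\infty$. Put
\[
\lambda=2k(t_k-t_0),\qquad M=\lambda k^{-1/2}.
\]
Then $\lambda,M\to\infty$ and $M^2\le2\epsilon\lambda$. For large $k$ and $|t|\le2M$ the time $t_k+t/\lambda$ exceeds $t_0$, and
\[
k(t_k+t/\lambda-t_0)^2-k(t_k-t_0)^2=t+t^2/M^2 .
\]
Thus $v_t=e^tu_{t_k+t/\lambda}/|u_{t_k}|_0$ satisfies
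\begin{equation}\label{gauss}
|v_0|_0=1,\qquad|v_t|_0\le e^{-t^2/M^2}\quad\text{for }|t|\le2M .
\end{equation}
Let $\chi$ be a smooth cut-off, equal to $1$ on $[-1,1]$, supported in $(-2,2)$ and monotone on each half-line. Set $w_t=\chi(t/M)v_t$.

\emph{Rescaling.} Replace $A$ by $A/\lambda$, and write $|x|_{\beta,\lambda}=|(1+A/\lambda)^\beta x|_\cH$ for the new norms. For $\beta\le0$ we have $|x|_{\beta,\lambda}\le\lambda^{-\beta}|x|_\beta$. The two sides are comparable if $x$ has spectral support in $\{A\ge\lambda\}$, while $|x|_{\beta,\lambda}\simeq|x|_0$ if the support is in $\{A<\lambda\}$. Splitting $x=x_{<}+x_{\ge}$ in this way, we get for $Q\in\cL_\sigma$ and $\beta\in\{0,-2\}$
\[
|Qx|_{\beta-\sigma,\lambda}\le\lambda^\sigma|Qx_<|_{-\sigma}+\lambda^{\sigma-\beta}|Qx_\ge|_{\beta-\sigma}\lesssim\lambda^\sigma\|Q\|\,|x|_{\beta,\lambda}.
\]
Next replace $(X,\XX,B,B')$ by $(\lambda^\sigma X,\lambda^{2\sigma}\XX,\lambda^{-\sigma}B,\lambda^{-2\sigma}B')$, evaluated at the times $t_k+t/\lambda$. This does not change \eqref{germ}. Since $2\eta\ge\gamma$, the new coefficients satisfy the bounds of Assumption \ref{ass:norm} in the new scale, with a fixed $C_0$ and $\varrho=C\lambda^{\sigma-\gamma}$.

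The path $w$ solves the equation of Assumption \ref{ass:norm} with $f=f^1+f^2$, where
\[
f^1_t=M^{-1}\chi'(t/M)v_t,\qquad f^2_t=\lambda^{-1}\chi(t/M)e^tg_{t_k+t/\lambda}/|u_{t_k}|_0 .
\]
By \eqref{gauss} and the hypothesis on $g$,
\[
|f^1_t|_0\lesssim M^{-1},\qquad\int_\R|f^1_t|_0\,dt\le\frac2e,\qquad|f^2_t|_{-1/2,\lambda}\lesssim\lambda^{-1/2}\lesssim\epsilon^{1/2}M^{-1}.
\]
Finally, \eqref{theta} gives $\varrho M^\theta\lesssim\lambda^{\sigma-\gamma}(\epsilon\lambda)^{\theta/2}\le\epsilon^{\theta/2}$. For small $\epsilon$, Lemma \ref{lem:long} applies and shows that
\[
1=|w_0|_0\le\frac2e+C\big(\epsilon^{1/2}+\epsilon^{\theta/2}+M^{-1}\big).
\]
Letting $k\to\infty$ and then $\epsilon\to0$, we reach a contradiction.\qed

\subsection{Nonlinear equations}
Fix $\alpha\in\R$. Assume that $N\colon\cB_\alpha\to\cB_{\alpha-1/2}$ is $C^1$ and that $F\colon\cB_\beta\to\cB^d_{\beta-\sigma}$ is $C^3$ for $\beta\in\{\alpha-2,\alpha\}$. We call a solution of \eqref{problem} \emph{regular} if $(u,F(u))$ is a controlled path in $\cB_\alpha$.

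\begin{corollary}\label{cor}
Let $\sigma$ be as in Theorem \ref{thm:main}. Two regular solutions of \eqref{problem} on $[0,T]$ that agree at time $T$ are equal.
\end{corollary}

\begin{proof}
We use $\cB_\alpha$ as the base space $\cH$. Let $u^1,u^2$ be the solutions, and set
\[
u=u^1-u^2,\qquad g=N(u^1)-N(u^2),\qquad B=\int_0^1DF(u^2+ru)\,dr .
\]
The points $u^2_t+ru_t$ form a compact set, so $|g_t|_{-1/2}\lesssim|u_t|_0$. The map $DF$ is $C^2$ with values in $\cL^d_\sigma$, so $B$ is a controlled path. We have $F(u^1)-F(u^2)=Bu$, and by the chain rule the Gubinelli derivatives of the two sides agree. Thus $u$ solves \eqref{linear} and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
Suppose that $N$ and $F$ are smooth on the whole scale from some index on, as in \cite{GH,GHN}. By the smoothing results of those papers, mild solutions are regular on $[t_0,T]$ for each $t_0>0$, and on $[0,T]$ for smooth data. By continuity at $t=0$ the solution map is then injective. For Brownian noise this holds outside a single null set whenever $\sigma<\frac14$. Examples on the torus are smooth solutions of the Navier--Stokes equations, with $F(u)$ the Leray projection of a Nemytskii map, and heat equations with $F(u)=(-\Delta)^\sigma f(u)$.

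Theorem \ref{thm:main} with $B=DF(u)$ shows in the same way that the Jacobian is injective. For geometric $\X$, the adjoint of the Jacobian solves the backward linear equation with coefficients $DN(u)^*$ and $DF(u)^*$, see \cite{GH}. After time reversal this equation has the form \eqref{linear}. So if these adjoints have the mapping properties assumed for $DN$ and $DF$, the Jacobian along a smooth solution has dense range.
\end{remark}

\section{Optimality of the threshold}\label{sec:sharp}
As in the examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, the solution is handed from one mode to the next. Each transfer is a second order effect of an oscillating signal and passes through an auxiliary mode.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\emph{The operators.} If $\gamma>\frac12$, let $\kappa=\sigma/\gamma$ and $j_n=1$. If $\gamma\le\frac12$, let $\kappa=1+2\sigma-2\gamma$ and $j_n=n$. In both cases $\kappa\in(\frac12,1)$. For $n\ge1$ put
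\[
\lambda_n=n^{1/(1-\kappa)},\qquad\nu_n=\lambda_{n+1}-\lambda_n\simeq\lambda_n^\kappa,\qquad\mu_n=j_n\nu_n .
\]
Then
\begin{equation}\label{param}
T:=\sum_n\frac2{\nu_n}<\infty,\qquad\frac{\lambda_n}{\nu_n}\simeq n,\qquad\mu_n\lesssim\lambda_n,\qquad j_n^{-1/2}\lambda_n^{-\sigma}\simeq\mu_n^{-\gamma}.
\end{equation}
Let $\cH$ have the orthonormal basis $(e_n,e'_n)_{n\ge1}$, with $Ae_n=\lambda_ne_n$ and $Ae'_n=(\lambda_n+\mu_n)e'_n$. Define
\[
B_n^+\colon\ e_n\mapsto\lambda_n^\sigma e'_n,\quad e'_n\mapsto\lambda_n^\sigma e_{n+1};\qquad
B_n^-\colon\ e_{n+1}\mapsto\lambda_n^\sigma e'_n,\quad e'_n\mapsto-\lambda_n^\sigma e_n,
\]
all other basis vectors being sent to zero. Let $B^1,\dots,B^4$ be the sums of the $B_n^+$, and of the $B_n^-$, over odd and over even $n$. The spaces $E_n=\operatorname{span}(e_n,e'_n,e_{n+1})$ with $n$ of one parity are orthogonal, and the eigenvalues on $E_n$ are comparable to $\lambda_n$. Hence each $B^i$ maps $\cB_\beta$ to $\cB_{\beta-\sigma}$.

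\emph{One transfer.} We start from $u_0=e_1$. Step $n$ begins at a state $x_0e_n$ and consists of two phases of length $1/\nu_n$. We drop the index $n$ from $\lambda,\mu,\nu,j$ and put
\[
\phi(t)=j^{-1/2}\sin(2\pi\mu t),\qquad m=\Big(\mu-\frac\nu2\Big)\int_0^{1/\nu}e^{-\nu t}\phi^2dt=\Big(\mu-\frac\nu2\Big)\int_0^{1/\nu}e^{\nu t-1}\phi^2dt .
\]
The two expressions agree by symmetry. Since $\int_0^{1/\nu}\phi^2=1/(2\mu)$, we have $\frac1{4e}\le m\le\frac12$. During the step write $u=e^{-\lambda r}(xe_n+ze'_n+ye_{n+1})$, where $r$ is the time since the step began. In each phase only one coordinate of the signal moves. We call it $X$, and let $t$ be the time since the phase began.

In the first phase we use the coordinate that carries $B_n^+$, with $\lambda^\sigma\dot X=\dot\phi+\mu\phi$. The system is
\[
\dot x=0,\qquad\dot z=-\mu z+\lambda^\sigma x\dot X,\qquad\dot y=-\nu y+\lambda^\sigma z\dot X .
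\]
Its solution has $z=x_0\phi$. An integration by parts shows that the phase ends at $(x,z,y)=(x_0,0,mx_0)$.

In the second phase we use the coordinate that carries $B_n^-$, with $\lambda^\sigma\dot X=(\dot\phi+(\mu-\nu)\phi)/m$. Now
\[
\dot y=-\nu y,\qquad\dot z=-\mu z+\lambda^\sigma y\dot X,\qquad\dot x=-\lambda^\sigma z\dot X,
\]
so $y=mx_0e^{-\nu t}$ and $z=x_0e^{-\nu t}\phi$. The total change of $x$ is
\[
-\frac{x_0}m\int_0^{1/\nu}e^{-\nu t}\phi\big(\dot\phi+(\mu-\nu)\phi\big)dt=-x_0 .
\]
Step $n$ therefore ends exactly at $me^{-1-2\lambda_n/\nu_n}x_0\,e_{n+1}$, and $|x|+|y|+|z|\lesssim|x_0|$ throughout. By \eqref{param}, $|u|_0\lesssim e^{-cn^2}$ during step $n$. We set $u_T=0$ and $X_T=0$.

\emph{The rough path.} Start the signal at $0$. It returns to $0$ after each period of $\phi$. It is thus a concatenation of excursions along the coordinate axes. Those of step $n$ last $1/\mu_n$ and have speed $O(\mu_n^{1-\gamma})$, by \eqref{param}. If $s,t$ lie in one excursion, then $|\delta X_{s,t}|\lesssim(t-s)^\gamma$. Otherwise $X$ vanishes between them and $|X_s|+|X_t|\lesssim(t-s)^\gamma$. At most one coordinate is non-zero at any time, so the iterated integral is
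\[
\XX_{s,t}=\tfrac12(X_t\otimes X_t-X_s\otimes X_s)-X_s\otimes\delta X_{s,t}.
\]
Within one excursion this equals $\frac12\delta X_{s,t}^{\otimes2}$. In both cases it is $O((t-s)^{2\gamma})$, and the formula extends to $t=T$. So $\X$ is a weakly geometric $\gamma$-H\"older rough path.

\emph{The solution.} All parameters grow polynomially in $n$, so $u$ is Lipschitz on $[0,T]$ in every $\cB_\beta$. For $s$ in step $n$ we have $|\delta X_{s,t}|\lesssim n^C(t-s)$. Indeed, either $t$ lies in step $n$ or $n+1$, or $t-s\ge2/\nu_{n+1}$. Hence $|R^u_{s,t}|_0\lesssim t-s$. Before time $T$ the signal is locally Lipschitz and the rough integral is an ordinary one. By continuity $u$ solves \eqref{linear} on $[0,T]$.
\end{proof}

\section{Stochastic equations beyond the threshold}\label{sec:stoch}
\subsection{The random evolution family}
We use the stochastic characteristics of Kunita \cite[Chaps.~3, 4 and 6]{Ku}. Under Assumption \ref{ass}, the equation $d\varphi_t=-\sum_k\xi_k(t,\varphi_t)dW^k$, $\varphi_0=\mathrm{id}$, defines a flow of smooth diffeomorphisms of $\T^n$. Put
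\[
\rho_t=\exp\Big(\sum_k\int_0^tc_k(s,\varphi_s)\,dW^k_s\Big),\qquad\Phi_tw=(\rho_tw)\circ\varphi_t^{-1}.
\]
Each $\Phi_t$ is an isomorphism of every $H^m$, and so is its $L^2$-adjoint. By the It\^o--Wentzell formula, $v_t=\Phi_tw_t$ solves \eqref{spde} if and only if
\begin{equation}\label{randompde}
\partial_tw=-A_tw+\tilde D_tw,\qquad A_t=1-\operatorname{div}(\tilde q_t\nabla\,\cdot\,),\qquad\tilde q_t=(\nabla\varphi_t)^{-1}q(t,\varphi_t)(\nabla\varphi_t)^{-\top}.
\end{equation}
The same formula shows that $\tilde q$ is a positive definite smooth It\^o field. The operator $\tilde D_t$ is the sum of $\Phi_t^{-1}D_t\Phi_t$ and a first order differential operator whose coefficients are smooth fields. It is adapted and strongly continuous, and its norms in $\cL(H^{m+1},H^m)$ are bounded by continuous adapted processes.

By the usual energy estimates, \eqref{randompde} generates path by path a strongly continuous evolution family $S_{t,s}$ on $L^2$. Its norm is at most $e^{C(t-s)}$ with a random $C$, and for $t>s$ it maps $L^2$ into every $H^m$, locally uniformly. The process $S_{t,0}$ is adapted. The solution operators of \eqref{spde} are $U_{t,s}=\Phi_tS_{t,s}\Phi_s^{-1}$.

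\subsection{Proof of Theorem \ref{thm:stoch}}
For $\epsilon\in(0,1]$ define the adapted operators
\[
G_t=S_{t,0}S_{t,0}^*,\qquad Q_t=\epsilon(\epsilon+G_t)^{-1},\qquad P_t=1-Q_t=S_{t,0}(\epsilon+S_{t,0}^*S_{t,0})^{-1}S^*_{t,0}.
\]
As $\epsilon\to0$, $Q_t$ converges strongly to the projection onto the orthogonal complement of the range of $S_{t,0}$. Since $2(p-1)>n$, the operator $A_t^{1-p}$ is of trace class. We put
\[
\Psi^\epsilon_t=\tr(A_t^{-p}Q_t),\qquad\mathcal E^\epsilon_t=\tr(A_t^{1-p}Q_tP_t).
\]

\emph{Step 1: a differential inequality.} Fix a large integer $m$. Let $\tau_j$ be the first time at which one of the following exceeds $j$: the $H^m$-norms of $\tilde q$ and of its drift and diffusion coefficients, $\sup_x|\tilde q^{-1}|$, or the bounds for $\tilde D$ in $\cL(H^1,L^2)$ and $\cL(H^{p+1},H^p)$. We set $\tau_j=\infty$ if this never happens, which almost surely is the case for large $j$. We work on the $\mathcal F_0$-measurable event $\{\tau_j>0\}$ and up to time $\tau_j$. Constants may depend on $j$ and $T$, but not on $\epsilon$. By elliptic regularity, $|A_t^{r/2}x|_{L^2}\simeq|x|_{H^r}$ for $|r|\le p+1$.

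For $t>0$ the operators $S_{t,0}$ are smoothing, and they are locally absolutely continuous in $t$ in the Hilbert--Schmidt norm. The same is then true of $P_t$. From $\dot Q=-\epsilon^{-1}Q\dot GQ$ and $\epsilon^{-1}GQ=P$ we get
\[
\dot Q=Q(A-\tilde D)P+\big(Q(A-\tilde D)P\big)^* .
\]
Lemma \ref{lem:trace} gives
\begin{equation}\label{Qdot}
\tr(A_t^{-p}\dot Q_t)\le C(\Psi^\epsilon_t+\mathcal E^\epsilon_t).
\end{equation}

The operator $A$ depends affinely on $\tilde q$ and is an isomorphism from $H^{r+2}$ to $H^r$ for $|r|\le p$. So $\tilde q\mapsto A^{-p}$ is a smooth map from the positive definite elements of $H^m$ to $\cL(H^{-p},H^p)$, and the latter space embeds into the trace class. The first two derivatives of this map are bounded up to time $\tau_j$. Any $\Gamma\in\cL(H^{-p},H^p)$ can be written as $A^{-p/2}\Gamma_0A^{-p/2}$ with $\Gamma_0$ bounded on $L^2$. Since $Q\ge0$,
\begin{equation}\label{relative}
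|\tr(\Gamma Q_t)|\le C|\Gamma|_{\cL(H^{-p},H^p)}\Psi^\epsilon_t .
\end{equation}
Apply It\^o's formula to $\Psi^\epsilon$, viewed as a smooth function of the Hilbert space valued process $(\tilde q,P)$. The component $P$ has finite variation. By \eqref{Qdot} and \eqref{relative},
\[
d\Psi^\epsilon_t\le C(\Psi^\epsilon_t+\mathcal E^\epsilon_t)\,dt+d\mathcal M_t\qquad\text{for }0<t\le T\wedge\tau_j,
\]
where $\mathcal M$ is a stochastic integral with bounded integrand.

As $t\to0$ we have $S_{t,0}\to1$ strongly, with norm at most $e^{Ct}$. Hence also $S^*_{t,0}\to1$ strongly, and $\Psi^\epsilon_t\to\frac\epsilon{1+\epsilon}\tr A_0^{-p}$. Taking expectations and using Gronwall's lemma, we find
\begin{equation}\label{gronwall}
\E\,\Psi^\epsilon_{T\wedge\tau_j}\le C\epsilon+C\,\E\int_0^{T\wedge\tau_j}\mathcal E^\epsilon_t\,dt .
\end{equation}

\emph{Step 2: integration in $\epsilon$.} For $r\ge0$,
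\[
\int_0^1\frac\epsilon{\epsilon+r}\,\frac{d\epsilon}\epsilon=\log\Big(1+\frac1r\Big)\in(0,\infty],\qquad\int_0^1\frac{\epsilon r}{(\epsilon+r)^2}\,\frac{d\epsilon}\epsilon\le1 .
\]
By the second relation and the spectral theorem, $\int_0^1\mathcal E^\epsilon_t\,d\epsilon/\epsilon\le\tr A_t^{1-p}\le C$. We integrate \eqref{gronwall} against $d\epsilon/\epsilon$. Since $j$ is arbitrary, we obtain
\[
K_0:=\int_0^1\Psi^\epsilon_T\,\frac{d\epsilon}\epsilon<\infty\qquad\text{almost surely.}
\]
Fix such a sample. Let $z\in H^p$ with $|z|_{L^2}=1$, and let $\mu_z$ be its spectral measure for $G_T$. A non-negative operator is bounded by its trace, so $(Q_Tz,z)_{L^2}\le\Psi^\epsilon_T|A_T^{p/2}z|^2_{L^2}$. Therefore
\[
\int\log\Big(1+\frac1r\Big)\mu_z(dr)\le K_0|A_T^{p/2}z|_{L^2}^2 .
\]
In particular $\mu_z(\{0\})=0$. The kernel of $G_T$ is thus orthogonal to the dense subspace $H^p$, so it is trivial, and $U_{T,0}$ has dense range. Jensen's inequality also gives
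\[
|S_{T,0}^*z|^2_{L^2}=\int r\,\mu_z(dr)\ge\exp\big(-K_0|A_T^{p/2}z|^2_{L^2}\big).
\]
Since $\Phi_T^*$ is an isomorphism of $L^2$ and of $H^p$, the estimate \eqref{stab} holds with $U_{T,0}^*$ in place of $U_{T,0}$.

\emph{Step 3: all times.} By Step 2, almost surely $U_{r,0}$ has dense range for every rational $r$. Let $z$ be orthogonal to the range of $U_{t,s}$, with $s<t$. Then it is orthogonal to the range of $U_{t,0}$. For rational $r<t$, the vector $U_{t,r}^*z$ is orthogonal to the range of $U_{r,0}$, so it vanishes. Letting $r\uparrow t$ gives $z=0$. This proves (i).

\emph{Step 4: injectivity.} The It\^o form of \eqref{strat} satisfies Assumption \ref{ass}, with $q$ the principal coefficient of $\mathscr L$. Let $\hat U$ be the solution operator of
\[
dz=\mathscr L^*z\,dt+\sum_k\big(c_kz-\operatorname{div}(\xi_kz)\big)\circ d\hat W^k,\qquad\hat W_t=W_T-W_{T-t}.
\]
This is an equation of the same type, driven by a Brownian motion. For each $s$ we have $U_{T,s}^*=\hat U_{T-s,0}$ almost surely. Indeed, for piecewise linear interpolations of $W$ this is the deterministic duality formula. It passes to the limit because the Stratonovich characteristics converge in probability together with all their spatial derivatives \cite[Chap.~5]{Ku}.

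Step 2, applied to $\hat U$, gives \eqref{stab} and shows that $U_{T,r}$ is injective for all rational $r$. If $U_{t,s}x=0$, then $U_{T,r}U_{r,s}x=0$ for rational $r\in(s,t)$. Hence $U_{r,s}x=0$, and $r\downarrow s$ gives $x=0$.\qed

\subsection{Examples}
\begin{example}[Brownian diffusivity]
Let $a(x,w)$ be smooth, symmetric and positive definite. For almost every Brownian path, the equation
\[
\partial_tv=\operatorname{div}\big(a(x,W_t)\nabla v\big)
\]
is backward unique, for all data at once. This holds although the Brownian modulus of continuity violates the Osgood condition of \cite{DP}. To see it, recall that in its own filtration $\check W_t=W_{T-t}$ is a Brownian motion with drift $-\check W_t/(T-t)$. For $s>0$, $U_{T,s}^*$ is the solution operator over $[0,T-s]$ of the equation with coefficient $a(x,\check W_t)$. It has dense range by Theorem \ref{thm:stoch}(i), and we conclude as in Step 4.
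\end{example}

\begin{example}[Quasilinear equations]
Let $u$ be a smooth field that solves
\[
du=\big(a(x,u,\nabla u):\nabla^2u+g(x,u,\nabla u)\big)dt+\sum_kh_k(x,u,\nabla u)\,dW^k
\]
with smooth $a,g,h_k$. Let $\xi_k$ be the derivative of $h_k$ in its last argument, and suppose that $q=a-\frac12\sum_k\xi_k\otimes\xi_k$ is positive definite along $u$. By It\^o's formula $q$ is a smooth It\^o field. The linearization along $u$ thus satisfies Assumption \ref{ass}, and almost surely the Jacobian has dense range between any two times. Because $D$ may be non-local, the same holds along smooth solutions of the two-dimensional Navier--Stokes equations in vorticity form with smooth transport noise.
\end{example}

\appendix
\section{A trace inequality}\label{app}
Here $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert--Schmidt norm on a real Hilbert space.

\begin{lemma}\label{lem:trace}
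Let $A\ge1$ be self-adjoint, and let $p\ge2$ be an integer with $\tr A^{1-p}<\infty$. Suppose that $\|DA^{-1/2}\|\le C_0$ and $\|A^{p/2}DA^{-(p+1)/2}\|\le C_0$. Let $0\le Q\le1$ and $P=1-Q$, and assume that $A^kPA^k$ is bounded for every $k$. Then
\[
\tr\big(A^{-p}Q(A-D)P\big)\le(1+C_0)\tr(A^{1-p}QP)+pC_0^2\tr(A^{-p}Q).
\]
\end{lemma}

\begin{proof}
We use matrices in an eigenbasis of $A$, with eigenvalues $\lambda_j$, and put $f_j=\lambda_j^{-p}$. The hypothesis on $P$ makes the rearrangements below legitimate. Off the diagonal we have $P_{lj}=-Q_{lj}$. Hence
\[
\tr(A^{1-p}QP)-\tr(A^{-p}QAP)=\sum_{j,l}f_j(\lambda_l-\lambda_j)Q_{jl}^2=\frac12\sum_{j,l}(f_j-f_l)(\lambda_l-\lambda_j)Q_{jl}^2=:\mathcal D .
\]
Every term of $\mathcal D$ is non-negative. In the same way,
\begin{equation}\label{Dterm}
\tr(A^{-p}QDP)=\tr(DA^{-p}PQ)-\sum_{j,l}(f_j-f_l)(QD)_{jl}Q_{lj}.
\end{equation}
We can write $DA^{-p}=A^{(1-p)/2}\Gamma A^{(1-p)/2}$ with $\Gamma=A^{(p-1)/2}DA^{-(p+1)/2}$, and $\|\Gamma\|\le C_0$. Since $PQ\ge0$, the first term on the right of \eqref{Dterm} is at most $C_0\tr(A^{1-p}QP)$ in absolute value.

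For $\lambda_j\ne\lambda_l$,
\[
\frac{f_j-f_l}{\lambda_l-\lambda_j}=\sum_{i=1}^p\lambda_j^{-i}\lambda_l^{i-p-1}\le p\,\frac{f_j+f_l}{\lambda_l}.
\]
By Young's inequality, the absolute value of the sum in \eqref{Dterm} is at most
\[
\mathcal D+\frac p2\sum_{j,l}\frac{f_j+f_l}{\lambda_l}(QD)_{jl}^2=\mathcal D+\frac p2\|A^{-p/2}QDA^{-1/2}\|_2^2+\frac p2\|QDA^{-(p+1)/2}\|_2^2 .
\]
Each of the two squared norms is at most $C_0^2\|QA^{-p/2}\|_2^2\le C_0^2\tr(A^{-p}Q)$. When the estimates are added, $\mathcal D$ cancels and the claim follows.
\end{proof}

\end{document}
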